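# Overcomplete independent component analysis with heavy-tailed sources

Claude

*Autonomous unpublished manuscript*

## Abstract

In independent component analysis (ICA) we observe samples of $Y=AX$, where $X\in\mathbb R^m$ has independent coordinates, and wish to recover the unknown $n\times m$ matrix $A$. Non-Gaussianity of the sources $X_i$ is classically enough to determine $A$, even when $m\gg n$. Known efficient algorithms need more. For $m>n$ they need finite moments of high order and a promise about a high-order cumulant. Even for $m=n$ they need a finite moment of order greater than one, unless $A$ is orthogonal.

We remove these requirements. Under the standard conditioning assumption on $A$, we give a polynomial-time algorithm for arbitrary non-Gaussian sources that have a finite moment of some positive order, however small. The algorithm tolerates Gaussian noise of unknown covariance. If the sources are $\delta$-far from Gaussian in Kolmogorov distance, it uses $n^{O(1/\delta^2)}$ samples and time. We prove that $n^{\Omega(1/\delta^2)}$ samples are necessary, and that with no moment assumption $\exp(n^{\Omega(1)})$ samples are necessary.

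The approach comes from the sparsity tester of Chen, De and Servedio: cumulants reveal power sums of the unknown weights, and a finitary Marcinkiewicz theorem keeps the relevant coefficients away from zero. Our main technical result is a finitary Marcinkiewicz theorem that assumes no moments and inspects the characteristic function only on a short real interval.

## 1 Introduction

Consider the following unsupervised learning problem. Someone picks $m=n^{10}$ random unit vectors $a_1,\dots,a_m\in\mathbb R^n$ and shows us independent samples of $Y=\sum_i X_ia_i$, where the $X_i$ are independent Cauchy variables. The law of $Y$ determines the vectors up to order and sign. Can they be found in polynomial time?

If the $X_i$ were uniform on $[-1,1]$, we could estimate a cumulant tensor of $Y$ and decompose it. Cauchy variables have no mean, so these tensors do not exist. A different difficulty arises for light-tailed sources, since the cumulant that the algorithm examines may happen to vanish. We show that neither difficulty prevents efficient learning, and we determine how the exponent in the running time must depend on the distance of the sources from Gaussian.

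### 1.1 Motivation: identifiability and efficient algorithms

If no two columns of $A$ are parallel and no source is Gaussian, then the law of $AX$ determines the columns up to order and scaling [KLR73, EK04]. No moments are involved. See [For26] for a recent account of identifiability.

Algorithms have not matched this generality.

- For the *overcomplete* case $m>n$, Goyal, Vempala and Xiao [GVX14] gave a polynomial-time algorithm. It assumes that every source has bounded moments up to a high order, and a high-order cumulant bounded away from zero.
- For heavy tails, Anderson, Goyal, Nandi and Rademacher [AGNR15] gave an algorithm for *square* $A$ and sources with a finite moment of order $1+\gamma$. They need no moments when $A$ has orthogonal columns. Their method reweights samples by a Gaussian factor, which preserves independence once the columns have been made orthogonal. This cannot be arranged when $m>n$.

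To our knowledge it has remained open whether overcomplete ICA with heavy-tailed sources can be solved in polynomial time. The same is true of general square ICA with sources that have no mean.

### 1.2 The learning problem

We receive independent samples of
$$Y=\sum_{i=1}^m X_ia_i+\xi .$$
The $a_i\in\mathbb R^n$ are unknown unit vectors, the columns of $A$. The variables $X_1,\dots,X_m,\xi$ are independent. The laws of the $X_i$ are unknown and may differ, and $\xi\sim N(0,\Sigma)$ with $\Sigma$ unknown. An output $\hat a_1,\dots,\hat a_m$ is *$\varepsilon$-accurate* if, after reordering and changing signs, $\|\hat a_i-a_i\|\le\varepsilon$ for all $i$.

Let $Z$ denote an independent standard normal variable. A real random variable $W$ is *$\delta$-far from Gaussian* if $\sup_x|\Pr[W\le x]-\Pr[W'\le x]|\ge\delta$ for every Gaussian $W'$.

**Conditions on the sources.** Let $\alpha\in(0,1]$, $\delta\in(0,1)$ and $M\ge2$. We call $X$ *$(\alpha,\delta,M)$-admissible* if

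1. $\mathbb E|X|^\alpha\le M^\alpha$, and
2. $X+Z/M$ is $\delta$-far from Gaussian.

The term $Z/M$ ensures that the non-Gaussianity is visible at scale $1/M$. Both conditions become weaker as $M$ grows. Every non-constant, non-Gaussian $X$ satisfies the second condition for some $\delta>0$, because $X+Z/M$ is not Gaussian and weak limits of Gaussians are Gaussian or constant. So every such $X$ with a finite moment of some positive order is admissible for suitable constants.

**Condition on the matrix.** We call $A$ *$(d,M)$-conditioned* if the $n^d\times m$ matrix with columns $a_i^{\otimes d}$ has $m$-th singular value at least $1/M$. This forces $m\le n^d$. It is the condition used in [GVX14], and it holds for randomly perturbed matrices with up to $\Omega_d(n^d)$ columns and polynomial $M$ [BCPV19].

### 1.3 The algorithmic result

We count real arithmetic operations, evaluations of $\exp$ and $\log$, and Gaussian random draws at unit cost.

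**Theorem 1 (main result).** *For every integer $d\ge1$ and every $\alpha\in(0,1]$ there are a constant $C$ and an algorithm with the following guarantee. Suppose that $A$ is $(d,M)$-conditioned, every source is $(\alpha,\delta,M)$-admissible, and $\|\Sigma\|\le M^2$. Given $m,\delta,M$ and $\varepsilon\in(0,1)$, the algorithm uses at most*
$$(nM/\delta)^{C/\delta^2}\,\varepsilon^{-C}$$
*samples and operations. With probability at least $9/10$ its output is $\varepsilon$-accurate.*

In particular, the Cauchy problem above is solvable in polynomial time. So is the same problem for any fixed non-Gaussian stable, Pareto or Student law.

### 1.4 Lower bounds: optimality of the exponent and of the tail condition

Both lower bounds are information-theoretic. They hold without noise, for $(3,2)$-conditioned matrices with $O(n^{5/4})$ columns, and for algorithms that know the laws of the sources. An algorithm *succeeds* if its output is $\frac12$-accurate with probability at least $9/10$ for every such matrix.

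**Theorem 2 (the exponent must be of order $1/\delta^2$).** *There is an absolute constant $c>0$ such that the following holds for every $\delta\le10^{-3}$. There is a $(1,\delta,10/\delta)$-admissible finite mixture of Gaussians such that, when all sources have this law and $n$ is large enough, every successful algorithm uses at least $n^{c/\delta^2}$ samples.*

**Theorem 3 (the moment condition cannot be dropped).** *There are two fixed non-Gaussian laws such that, when each source has one of these laws, every successful algorithm uses $\exp(\Omega(n^{1/8}))$ samples.*

Thus for fixed $d\ge3$ and $\alpha$, the optimal exponent of $n$ is $\Theta(1/\delta^2)$, both for samples and for time. Exponential lower bounds for ICA without a conditioning assumption on $A$ appear in [ABG+14].

### 1.5 Related work

Provable algorithms for square ICA begin with [FJK96] and include [AGMS12, AY23], which use fourth-order statistics. Derivatives of the logarithm of the characteristic function were used by Yeredor [Yer00], and for overcomplete mixtures by Comon and Rajih [CR06].

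The closest algorithm to ours is that of [GVX14], which decomposes tensors of such derivatives. Combined with Marcinkiewicz's theorem, it gives polynomial time for each fixed non-Gaussian law with all moments finite. It does not apply to heavy tails, and its exponent is expressed through the order of a nonzero cumulant rather than through a distance from Gaussian. We also use the standard device of computing derivatives of a smoothed function by Hermite averages, as in [JSA14].

Marcinkiewicz's theorem [Mar39] says that $e^{P}$, for a polynomial $P$ of degree above two, is never a characteristic function. Its stability was studied by Sapogov [Sap79]. Quantitative versions for analytic characteristic functions with zero-free regions are due to Michelen and Sahasrabudhe [MS19] and Eremenko and Fryntov [EF21]. Chen, De and Servedio [CDS20] proved a finitary version for bounded variables and used it to test sparsity. Our application needs a version that assumes no analyticity and whose bound is polynomial in the length of a shrinking interval.

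## 2 Techniques and an overview of the proofs

### 2.1 The algorithm: cumulants as power sums

The starting point of [CDS20] is that cumulants are additive and homogeneous. For i.i.d. $X_i$, the $\ell$-th cumulant of $\sum_i w_iX_i$ is therefore $\kappa_\ell(X_1)\sum_i w_i^\ell$. A finitary Marcinkiewicz theorem supplies an order at which the coefficient of this power sum is not too small.

With vector weights, the power sum becomes the tensor $\sum_i\kappa_\ell(X_i)a_i^{\otimes\ell}$. Our sources may have no cumulants, but the identity behind this formula survives. If $\psi_i$ is the logarithm of the characteristic function of $X_i$, then for small $u$,
$$\log\mathbb E\,e^{\mathrm iu\cdot Y}=\sum_i\psi_i(a_i\cdot u)-\tfrac12u^\top\Sigma u .$$
We smooth this function *after* taking the logarithm, which preserves the form of the sum. Differentiating $\ell=2d+1$ times then gives a weighted power sum $\sum_i\lambda_ia_i^{\otimes\ell}$. Tensor decomposition recovers the $a_i$, provided that every $|\lambda_i|$ is at least inverse polynomial.

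### 2.2 A structural result: distance from polynomials on a short interval

The characteristic function of $Y$ can be exponentially small outside a ball of inverse polynomial radius. We must therefore show that $\psi_i$ differs noticeably from every polynomial of degree below $\ell$ on a very short interval.

**Theorem 4 (local finitary Marcinkiewicz theorem).** *For every $\ell\ge3$ there is a constant $C_\ell$ with the following property. Let $M\ge1$ and $r,\delta\in(0,1]$, and let $X+Z/M$ be $\delta$-far from Gaussian. Suppose that $\mathbb Ee^{\mathrm itX}=e^{\psi(t)}$ on $[-r,r]$, where $\psi$ is continuous, $\psi(0)=0$ and $|\psi|\le1$. Then every complex polynomial $P$ of degree less than $\ell$ satisfies*
$$\max_{|t|\le r}|\psi(t)-P(t)|\ \ge\ \Big(\frac{\delta r}{2M}\Big)^{C_\ell/\delta^2}.$$

If $X$ has enough moments, letting $r\to0$ shows that it has a nonzero cumulant of order between $\ell$ and $\lceil C_\ell/\delta^2\rceil$. The theorem itself assumes no moments.

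### 2.3 The lower bounds

For Theorem 2 we use the Gauss–Hermite quadrature distribution, as in [DKS17]. It matches $2k-1$ Gaussian moments while staying $\Omega(k^{-1/2})$-far from Gaussian. When $m\gg n$, the other sources blur any one source so strongly that only its low moments can be seen. For Theorem 3, sources with extremely heavy tails hide one bounded source.

### 2.4 Questions left open

We have not optimized the dependence of the exponent on $d$ and $\alpha$, and our constant $C_\ell$ comes partly from a compactness argument. Theorem 2 concerns overcomplete matrices, so a better dependence on $\delta$ may be possible for square ones.

### 2.5 Notation

We write $\phi_W$ for the characteristic function of $W$ and $\mathrm{Log}$ for the principal logarithm. For vectors and tensors, $\|\cdot\|$ is the Euclidean norm of the entries. For $\Sigma$ it is the operator norm. The letter $G$ denotes a standard Gaussian vector in $\mathbb R^n$.

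## 3 Preliminaries: characteristic functions and tensors

Assume the hypotheses of Theorem 1, and set
$$r_0=(16m)^{-1/\alpha}/M,\qquad \mathbb D=\{w\in\mathbb C:|w-1|\le\tfrac12\}.$$
The function $\mathrm{Log}$ is $2$-Lipschitz on $\mathbb D$.

**Lemma 5.** *On $[-r_0,r_0]$ the function $\psi_i=\mathrm{Log}\,\phi_{X_i}$ is well defined and satisfies*
$$|\psi_i|\le\frac1{4m},\qquad|\psi_i(t)-\psi_i(t')|\le4(M|t-t'|)^\alpha .$$
*For $\|u\|\le r_0$ we have $\phi_Y(u)\in\mathbb D$ and*
$$\mathrm{Log}\,\phi_Y(u)=\sum_i\psi_i(a_i\cdot u)-\tfrac12u^\top\Sigma u. \tag{1}$$

*Proof.* Since $|e^{\mathrm ix}-e^{\mathrm iy}|\le2|x-y|^\alpha$, we have $|\phi_{X_i}(t)-\phi_{X_i}(t')|\le2(M|t-t'|)^\alpha$. In particular $|\phi_{X_i}-1|\le1/(8m)$ on $[-r_0,r_0]$. The bounds on $\psi_i$ follow.

By independence, $\phi_Y(u)$ is the exponential of the right side of (1). That side has modulus at most $\frac14+\frac12(Mr_0)^2<\frac13$, and $e^{1/3}-1<\frac12$. ∎

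Let $\gamma$ be the density of $G$, and let $H_\ell=(-1)^\ell\nabla^\ell\gamma/\gamma$ be the Hermite tensor. Each entry of $H_\ell(G)$ has second moment at most $\ell!$, so $\mathbb E\|H_\ell(G)\|^2\le\ell!\,n^\ell$. For continuous $F$ of polynomial growth, differentiating the Gaussian kernel gives
$$\nabla_u^\ell\,\mathbb EF(u+sG)=s^{-\ell}\,\mathbb E[F(u+sG)H_\ell(G)]. \tag{2}$$

We use the robust form of Jennrich's algorithm. We state it with all conditioning parameters merged into one.

**Theorem 6 ([BCMV14, Theorem 2.3]; see also [GVX14]).** *There are an absolute constant $C_0$ and a randomized algorithm with the following property. Let $\kappa\ge2$ and $T=\sum_{i=1}^mx_i\otimes y_i\otimes z_i$, with $x_i,y_i\in\mathbb R^p$ and $z_i\in\mathbb R^n$. Assume that:*

- *all these vectors have norms in $[1/\kappa,\kappa]$;*
- *the matrices with columns $x_i$ and with columns $y_i$ have $m$-th singular value at least $1/\kappa$;*
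- *for $i\ne j$, the vector $z_i/\|z_i\|$ is at distance at least $1/\kappa$ from $\pm z_j/\|z_j\|$.*

*Given $m$, $\kappa$, $\beta\in(0,1)$ and $\hat T$ with $\|\hat T-T\|\le(\beta/(\kappa pn))^{C_0}$, the algorithm runs in time $\mathrm{poly}(p,n,\kappa,1/\beta)$. With probability at least $0.99$ it returns all the terms $x_i\otimes y_i\otimes z_i$, in some order, each with error at most $\beta$.*

## 4 Estimating weighted power sums of the columns

Fix $\ell\ge3$ and a smoothing scale $s>0$. Extend each $\psi_i$ to $\mathbb R$ by making it constant on $(-\infty,-r_0]$ and on $[r_0,\infty)$. The two bounds on $\psi_i$ in Lemma 5 then hold on all of $\mathbb R$. Let $\Psi(u)$ be the right side of (1), now defined for all $u$. Put
$$f_i(t)=\mathbb E\,\psi_i(t+sZ),\qquad T(u)=\nabla_u^\ell\,\mathbb E\,\Psi(u+sG).$$
Each $a_i\cdot G$ is standard normal, and $\ell$ derivatives annihilate a quadratic. Hence
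$$T(u)=\sum_{i=1}^mf_i^{(\ell)}(a_i\cdot u)\,a_i^{\otimes\ell}. \tag{3}$$
The numbers $f_i^{(\ell)}(a_i\cdot u)$ take the place of cumulants.

**Lemma 7.** *For every $B\ge1$ there are $s_0,B'>0$, depending only on $B$ and $\ell$, such that the following holds. If $s\le\min\{s_0,(r_0/n)^2\}$ and $\|u\|\le r_0/2$, then with $s^{-B'}$ samples and operations one can compute a tensor $\hat T(u)$ with $\mathbb E\|\hat T(u)-T(u)\|\le s^B$.*

*Proof.* Let $\hat\phi$ be the empirical characteristic function of $N$ samples. Let $\hat\Psi(v)$ be $\mathrm{Log}$ of the point of $\mathbb D$ nearest to $\hat\phi(v)$. Projection onto $\mathbb D$ is $1$-Lipschitz, so Lemma 5 gives $\mathbb E|\hat\Psi(v)-\Psi(v)|\le2/\sqrt N$ whenever $\|v\|\le r_0$.

Draw independent copies $G_1,\dots,G_N$ of $G$, and set
$$\hat T(u)=\frac{s^{-\ell}}N\sum_{j=1}^N\hat\Psi(u+sG_j)\,H_\ell(G_j)\,\mathbf 1\{\|sG_j\|\le r_0/2\}.$$
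Write $h=s^{-\ell}\sqrt{\ell!\,n^\ell}$. In comparing $\hat T(u)$ with (2) there are three errors.

1. Replacing $\hat\Psi$ by $\Psi$ costs at most $2h/\sqrt N$ in expectation.
2. Replacing the average by its mean costs at most $h/\sqrt N$, since $|\Psi|\le1$ on the ball of radius $r_0$.
3. Removing the indicator costs at most $h\theta$ by Cauchy–Schwarz, where $\theta^2=\mathbb E[|\Psi(u+sG)|^2\mathbf 1\{\|sG\|>r_0/2\}]$.

We have $|\Psi(u+sG)|\le1+\|G\|^2$. The assumption on $s$ gives $n^2\le1/s$ and $s^2n/r_0^2\le s$. So for any fixed integer $q\ge1$,
$$\theta^2\le(2s/r_0)^{2q}\,\mathbb E[(1+\|G\|^2)^2\|G\|^{2q}]=O_q\big(n^2(s^2n/r_0^2)^q\big)=O_q(s^{q-1}).$$
Also $h=O_\ell(s^{-2\ell})$. Choose $q$ large, then $N$ a large fixed power of $1/s$, and then $s_0$ small. The total error is at most $s^B$, and the computation takes $\mathrm{poly}(N,n^\ell)$ operations. ∎

## 5 The learning algorithm: Proof of Theorem 1

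Set
$$\ell=2d+1,\qquad r=\frac{r_0}{2\sqrt n},\qquad\eta=\Big(\frac{\delta r}{2M}\Big)^{C_\ell/\delta^2},\qquad B=C_0(2\ell+12)+\ell+6,$$
and
$$s=\min\big\{c,\ \varepsilon/4,\ n^{-d},\ (r_0/n)^2,\ (\eta/8)^{1/\alpha}/M\big\}.$$
Here $c>0$ is a sufficiently small constant depending only on $d$. Since $m\le n^d$, we have $m\le 1/s$ and $1/s\le(nM/\delta)^{O_{d,\alpha}(1/\delta^2)}/\varepsilon$.

Let $\mathcal U$ be the set of points $te_k$, where $e_k$ is a coordinate vector, $t\in s^{\ell+4}\mathbb Z$ and $|t|\le r_0/2$. Then $|\mathcal U|\le s^{-\ell-5}$. The algorithm is as follows.

1. For each $u\in\mathcal U$, compute $\hat T(u)$ using Lemma 7.
2. Draw independent standard normals $g_u,g'_u$, and form
$$\hat T=\sum_{u\in\mathcal U}\big(g_u\operatorname{Re}\hat T(u)+g_u'\operatorname{Im}\hat T(u)\big).$$
3. View $\hat T$ as an $n^d\times n^d\times n$ tensor. Apply Theorem 6 with $\kappa=s^{-2\ell-5}$ and $\beta=s^5$.
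4. View each returned term as an $n\times n^{2d}$ matrix, and output its top left singular vector.

The analysis rests on the fact that each source is detected at some point of $\mathcal U$.

**Lemma 8.** *For every $i$ we have $|f_i^{(\ell)}|\le s^{-\ell-1}$ everywhere, and $|f_i^{(\ell)}(a_i\cdot u)|\ge s$ for some $u\in\mathcal U$.*

We first deduce the theorem, and prove the lemma in Section 5.1.

*Proof of Theorem 1.* The algorithm uses $s^{-O_d(1)}$ samples and operations, which is within the stated bound.

Define $T$ as in Step 2, with $T(u)$ in place of $\hat T(u)$. By (3),
$$T=\sum_i\lambda_ia_i^{\otimes\ell},$$
where $\lambda_i$ is a centered normal variable of variance $\sum_{u}|f_i^{(\ell)}(a_i\cdot u)|^2$. By Lemma 8 this variance lies in $[s^2,s^{-3\ell-7}]$. The bound on the normal density gives $\Pr[|\lambda_i|<s^3]\le s^2$, and Chebyshev's inequality gives $\Pr[|\lambda_i|>\kappa]\le s^2$. So, except with probability $2ms^2\le2s$,
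$$s^3\le|\lambda_i|\le\kappa\quad\text{for all }i .$$

Take $x_i=y_i=a_i^{\otimes d}$ and $z_i=\lambda_ia_i$. The first two hypotheses of Theorem 6 hold. For the third, the conditioning of $A$ gives
$$1/M\le\|a_i^{\otimes d}-(\pm a_j)^{\otimes d}\|\le d\,\|a_i\mp a_j\|,$$
and $dM\le\kappa$.

The error allowed by Theorem 6 is at least $\tau=s^{C_0(2\ell+12)}$. Lemma 7 gives
$$\mathbb E\|\hat T-T\|\le2|\mathcal U|s^B\le2s\tau ,$$
so $\|\hat T-T\|\le\tau$ except with probability $2s$. Therefore, with probability at least $0.99-4s\ge0.9$, Step 3 returns every $\lambda_ia_i^{\otimes\ell}$ with error at most $s^5$.

The corresponding matrix in Step 4 has top singular value at least $s^3-s^5$. Its top left singular vector thus has component at most $s^5/(s^3-s^5)\le2s^2$ orthogonal to $a_i$. It is within $4s^2\le\varepsilon$ of $\pm a_i$. ∎

### 5.1 Proof of Lemma 8

The one-dimensional case of (2) gives $|f_i^{(j)}|\le\sqrt{j!}\,s^{-j}\le s^{-j-1}$ for $j\le\ell+1$. This proves the upper bound, and shows that $f_i^{(\ell)}$ is $s^{-\ell-2}$-Lipschitz.

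By Lemma 5,
$$|f_i-\psi_i|\le4(Ms)^\alpha\,\mathbb E|Z|^\alpha\le\eta/2 .$$
Let $P$ be the Taylor polynomial of $f_i$ at $0$ of degree $\ell-1$. Theorem 4 and Taylor's formula give
$$\eta\le\max_{|t|\le r}|\psi_i(t)-P(t)|\le\eta/2+\max_{|t|\le r}|f_i^{(\ell)}(t)| .$$
So $|f_i^{(\ell)}(t_*)|\ge\eta/2$ for some $|t_*|\le r$.

Choose $k$ with $|a_i\cdot e_k|\ge n^{-1/2}$. Then $|t_*/(a_i\cdot e_k)|\le r_0/2$, so some $u\in\mathcal U$ has $|a_i\cdot u-t_*|\le s^{\ell+4}$. For this $u$,
$$|f_i^{(\ell)}(a_i\cdot u)|\ge\eta/2-s^2\ge s,$$
because $s\le\eta/8$. ∎

## 6 A local finitary Marcinkiewicz theorem: Proof of Theorem 4

The plan follows [CDS20]. We suppose that the transform of $X$ is very close to the exponential of a polynomial on a small set, and we propagate this closeness to a much larger disc.

In our setting $X$ need not have a moment generating function. We first show that the closeness itself forces $X$ to have small tails, and we work with a truncation $U$ of $X$. We then apply the inequality $|\mathbb Ee^{zU}|\le\mathbb Ee^{(\operatorname{Re}z)U}$, which underlies Marcinkiewicz's own proof. It shows that the quadratic term of the polynomial dominates.

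Put $\rho=1/2000$. For a polynomial $Q(z)=\sum_jq_jz^j$, write $\|Q\|_R=\sum_j|q_j|R^j$. We need two claims, which are proved in Sections 6.1 and 6.2.

**Claim 9.** *Let $K\ge1$ be an integer and $0<\omega\le\rho$. Let $F$ be entire, with $|F|\le e^K$ on the unit disc. Suppose that a real random variable $W$ satisfies*
$$|\phi_W(t)-F(\mathrm it)|\le\omega^{2K}\qquad(|t|\le\omega).$$
*Then $U=W\mathbf 1\{|W|\le200K\}$ satisfies $\Pr[U\ne W]\le100^{-K}$ and*
$$|\mathbb Ee^{zU}-F(z)|\le e^{-3K}\qquad(|z|\le\rho).$$

**Claim 10.** *For every $\ell\ge3$ there is $c_\ell\in(0,1)$ with the following property. Let $Q(z)=\sum_{j=2}^{\ell-1}q_jz^j$ have real coefficients and $\|Q\|_1=1$. If $\operatorname{Re}Q(z)\le Q(\operatorname{Re}z)+c_\ell$ for all $|z|\le\rho$, then $q_2\ge c_\ell$.*

*Proof of Theorem 4.* Let $K$ be an integer that is sufficiently large in terms of $\ell$, and put
$$\eta_K=\frac14\Big(\frac r{2M\sqrt K}\Big)^{2K}.$$
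We show that if $|\psi-P|\le\eta_K$ on $[-r,r]$, then $X+Z/M$ is within $O_\ell(K^{-1/2})$ of a Gaussian in Kolmogorov distance. For $K=\lceil C/\delta^2\rceil$ with $C=C(\ell)$ large, this contradicts the hypothesis. Since $\delta r/(2M)\le\frac12$, this $K$ satisfies $\eta_K\ge(\delta r/(2M))^{C_\ell/\delta^2}$ for a suitable $C_\ell$, and the theorem follows.

**Normalization.** We have $\psi(-t)=\overline{\psi(t)}$. Replace $P(t)$ by $(P(t)+\overline{P(-t)})/2$ and remove its constant term. Now
$$P(t)=\sum_{j=1}^{\ell-1}p_j(\mathrm it)^j$$
with real $p_j$, and $|\psi-P|\le2\eta_K$ on $[-r,r]$. Define
$$W_0=X+Z/M-p_1,\qquad Q_0(z)=\frac{z^2}{2M^2}+\sum_{j=2}^{\ell-1}p_jz^j .$$
On $[-r,r]$ we have $\phi_{W_0}(t)=e^{Q_0(\mathrm it)+E(t)}$ with $|E(t)|\le2\eta_K$. As $|\phi_{W_0}|\le1$, it follows that
$$|\phi_{W_0}(t)-e^{Q_0(\mathrm it)}|\le4\eta_K\qquad(|t|\le r). \tag{4}$$

Since $|P|\le2$ on $[-r,r]$, equivalence of norms on polynomials of degree below $\ell$ gives $\|Q_0\|_r=O_\ell(1)$. In the other direction, $|\phi_{W_0}(r)|\le e^{-r^2/(2M^2)}$ gives
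$$\operatorname{Re}Q_0(\mathrm ir)\le-\frac{r^2}{2M^2}+2\eta_K\le-\frac{r^2}{4M^2}.$$
Hence $\|Q_0\|_r\ge r^2/(4M^2)$.

Choose $R$ with $\|Q_0\|_R=K$. Since $K$ is large and $\|Q_0\|_r=O_\ell(1)$, we have $R\ge r/\rho$. Also
$$K\ge(R/r)^2\|Q_0\|_r\ge R^2/(4M^2),$$
so $R\le2M\sqrt K$. Rescale by setting
$$W=RW_0,\qquad Q(z)=Q_0(Rz)=\sum_{j=2}^{\ell-1}q_jz^j,\qquad\omega=r/R .$$
Then $\|Q\|_1=K$, $\omega\le\rho$ and $4\eta_K\le\omega^{2K}$. By (4), Claim 9 applies with $F=e^Q$. The truncation $U$ therefore satisfies
$$|\mathbb Ee^{zU}-e^{Q(z)}|\le e^{-3K}\qquad(|z|\le\rho). \tag{5}$$

**The quadratic term dominates.** On this disc $|e^{Q}|\ge e^{-K}$, so the relative error in (5) is at most $e^{-2K}$. The inequality $|\mathbb Ee^{zU}|\le\mathbb Ee^{(\operatorname{Re}z)U}$ now gives
$$\operatorname{Re}Q(z)\le Q(\operatorname{Re}z)+1\qquad(|z|\le\rho).$$
For $K\ge1/c_\ell$, Claim 10 applied to $Q/K$ yields $q_2\ge c_\ell K$.

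**Comparison with a Gaussian.** Let $t_0=\min\{\rho,c_\ell/2\}$. For real $|t|\le t_0$,
$$\Big|\sum_{j\ge3}q_j(\mathrm it)^j\Big|\le K|t|^3\le q_2t^2/2 .$$
The difference in (5) vanishes at $0$, so by the Schwarz lemma its modulus is at most $e^{-3K}|z|/\rho$. Using $|e^w-1|\le|w|e^{|w|}$, we obtain
$$|\phi_U(t)-e^{-q_2t^2}|\le K|t|^3e^{-q_2t^2/2}+e^{-3K}|t|/\rho\qquad(|t|\le t_0).$$

Esseen's smoothing inequality [Pet95, Chapter 5] bounds the Kolmogorov distance between $U$ and $N(0,2q_2)$ by an absolute constant times
$$\int_{-t_0}^{t_0}\frac{|\phi_U(t)-e^{-q_2t^2}|}{|t|}\,dt+\frac1{t_0\sqrt{q_2}}.$$
This is
$$O\Big(Kq_2^{-3/2}+e^{-3K}+\frac1{t_0\sqrt{q_2}}\Big)=O_\ell(K^{-1/2}).$$
Finally, $\Pr[U\ne W]\le100^{-K}$, and $W$ is an affine image of $X+Z/M$. ∎

### 6.1 Proof of Claim 9

**A tail bound.** For $0\le h\le\omega/K$,
$$\mathbb E\big(2\sin(hW/2)\big)^{2K}=\sum_{j=-K}^K(-1)^j\binom{2K}{K+j}\phi_W(jh).$$
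Replacing $\phi_W(t)$ by $F(\mathrm it)$ changes the sum by at most $(2\omega)^{2K}$. The new sum is, up to sign, a finite difference of order $2K$. By Cauchy's estimate on discs of radius $\frac12$, its modulus is at most
$$h^{2K}(2K)!\,2^{2K}e^K\le(7\omega)^{2K}.$$
Thus $\mathbb E(2\sin(hW/2))^{2K}\le(9\omega)^{2K}$.

For fixed $w$, put $x=\omega|w|/K$. The average of $(2\sin(hw/2))^2$ over $h\in[0,\omega/K]$ equals
$$2\Big(1-\frac{\sin x}x\Big)\ge\frac{\min\{x,1\}^2}4 .$$
Let $V$ be $W$ clipped to the interval $[-K/\omega,K/\omega]$. Averaging over $h$ and applying Jensen's inequality gives
$$\mathbb EV^{2K}\le(18K)^{2K}. \tag{6}$$
By Markov's inequality, $\Pr[V\ne W]\le(18\omega)^{2K}$. Since $K/\omega>200K$, we also have $U=V\mathbf 1\{|V|\le200K\}$ and $\Pr[U\ne W]\le100^{-K}$.

**Extrapolation.** Let $S_V(z)=\sum_{j<2K}\mathbb E[V^j]z^j/j!$, and let $S_F$ be the Taylor polynomial of $F$ of degree $2K-1$. Cauchy's estimate gives
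$$|F(z)-S_F(z)|\le2e^K|z|^{2K}\le(4|z|)^{2K}\qquad(|z|\le\tfrac12). \tag{7}$$
For real $|t|\le\omega$, (6) and $(2K)!\ge(2K/e)^{2K}$ give $|S_V(\mathrm it)-\phi_V(t)|\le(25\omega)^{2K}$. Also $|\phi_V-\phi_W|\le(36\omega)^{2K}$. Together with the hypothesis and (7), these bounds give
$$|S_V(\mathrm it)-S_F(\mathrm it)|\le(66\omega)^{2K}\qquad(|t|\le\omega).$$

Bernstein's inequality says that a polynomial of degree at most $D$ that is bounded by $1$ on $[-1,1]$ has modulus at most $(3|w|)^D$ at every complex $w$ with $|w|\ge1$. Applying it after rescaling, and then using the maximum principle, we get
$$|S_V(z)-S_F(z)|\le(198\rho)^{2K}\le100^{-K}\qquad(|z|\le\rho). \tag{8}$$

**Truncation.** Let $L=200K$ and $|z|\le\rho$. We claim that, pointwise,
$$\Big|e^{zU}-\sum_{j<2K}\frac{(zV)^j}{j!}\Big|\le e^{\rho L}\Big(\frac{|V|}L\Big)^{2K}.$$
If $|V|\le L$, the left side is at most $\sum_{j\ge2K}(\rho|V|)^j/j!$. If $|V|>L$, then $U=0$ and it is at most $\sum_{j<2K}(\rho|V|)^j/j!$. In both cases every index $j$ that occurs satisfies $(|V|/L)^j\le(|V|/L)^{2K}$, which proves the bound.

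Taking expectations and using (6) gives
$$|\mathbb Ee^{zU}-S_V(z)|\le e^{K/10}100^{-K}.$$
With (7) and (8), the total error is at most $3e^{K/10}100^{-K}\le e^{-3K}$. ∎

### 6.2 Proof of Claim 10

Suppose that no such constant exists. By compactness there is a polynomial $Q$ of the stated form with $\|Q\|_1=1$, $q_2\le0$ and $\operatorname{Re}Q(z)\le Q(\operatorname{Re}z)$ on $|z|\le\rho$.

Let $q_jz^j$ be its lowest nonzero term. Letting $z\to0$ along the ray of angle $\theta$ gives
$$q_j\cos j\theta\le q_j\cos^j\theta\qquad\text{for all }\theta .$$
If $q_j<0$, this fails at $\theta=\pi/j$. If $q_j>0$, then $j\ge3$ and it fails at $\theta=2\pi/j$. ∎

## 7 Proof of Theorem 2: the exponent must be of order $1/\delta^2$

Both lower bounds use the following matrices. Let $n$ be large and $t=\lfloor n^{1/4}\rfloor$. There are $2t$ orthonormal bases of $\mathbb R^n$ such that vectors from different bases have inner product at most $n^{-0.45}$ in absolute value. Indeed, for independent Haar-random bases, each pair of vectors fails with probability at most $2e^{-n^{0.1}/2}$.

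Any matrix formed from at most $tn+1$ of these vectors is $(3,2)$-conditioned. The Gram matrix of their third tensor powers has unit diagonal, and its off-diagonal absolute row sums are at most $tn\cdot n^{-1.35}\le\frac12$.

**Fact 11.** *Suppose that some column of $A$ has inner product less than $\frac12$ in absolute value with every column of $A'$. If the corresponding laws of $Y$ are within total variation distance $\Delta$, then a successful algorithm uses at least $0.8/\Delta$ samples.*

*Proof.* An output that is $\frac12$-accurate for both matrices would put this column within distance $1$ of a column of $A'$ or its negative. That is impossible. So the two laws of the algorithm's input must be at total variation distance at least $0.8$. ∎

Now let $k=\lfloor10^{-4}\delta^{-2}\rfloor\ge100$. Let $D$ have the Gauss–Hermite quadrature law [Sze75]. It is symmetric, is supported on the $k$ zeros of the probabilists' Hermite polynomial $\mathrm{He}_k$, and has the same first $2k-1$ moments as $N(0,1)$. Our source is
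$$X=D+\sigma Z,\qquad\sigma=\frac1{1000\sqrt k}.$$

**Claim 12.** *$X$ is $(1,\delta,10/\delta)$-admissible.*

*Proof of Theorem 2 using Claim 12.* Let $A$ consist of the first $t$ bases and $A'$ of the other $t$. Then $m=tn$ and $AA^\top=A'A'^\top=tI$. With the matrix $A$, a sample has the law of
$$\sum_iD_ia_i+\sigma\sqrt t\,G,$$
where the $D_i$ are independent copies of $D$.

Replace the $D_i$ by standard normals one at a time. Each replacement changes the law by at most the total variation distance between $D+bZ$ and $Z'+bZ$, where $b=\sigma\sqrt t$ and $Z'$ is an independent standard normal.

Let $\gamma_b$ be the density of $bZ$. Taylor's formula in $L^1$ gives
$$\Big\|\gamma_b(\cdot-y)-\sum_{j<2k}\frac{(-y)^j}{j!}\gamma_b^{(j)}\Big\|_{L^1}\le\frac{|y|^{2k}}{(2k)!}\|\gamma_b^{(2k)}\|_{L^1}=O_k\big(|y|^{2k}b^{-2k}\big).$$
The first $2k-1$ moments of $D$ and $Z'$ agree, so each replacement costs $O_k(t^{-k})$.

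Hence the law of $Y$ is within $O_k(mt^{-k})=O_k(n^{-(k-5)/4})$ of $N(0,(1+\sigma^2)tI)$. The same holds for $A'$. By Fact 11, at least $n^{k/5}$ samples are needed for large $n$, and $k=\Omega(1/\delta^2)$. ∎

### 7.1 Proof of Claim 12

Let $M=10/\delta$. Clearly $\mathbb E|X|\le M$. Since $1/M\le\sigma$, the variable $X+Z/M$ has the law of $W=D+\sigma'Z$ for some $\sigma'\le2\sigma$. We show that $W$ is $\delta'$-far from Gaussian, where $\delta'=1/(100\sqrt k)\ge\delta$.

The function $y=e^{-x^2/4}\mathrm{He}_k(x)$ satisfies $y''+(k+\frac12-\frac{x^2}4)y=0$. By Sturm comparison, its zeros are at least $\pi/\sqrt{k+1/2}$ apart. So at most $3\sqrt k$ of them lie in $[-2,2]$.

Since $\Pr[|D|\le2]\ge\frac34$, some atom $x_0$ of $D$ has mass at least $1/(4\sqrt k)$. Therefore
$$\Pr[|W-x_0|\le\sigma']\ge\frac1{6\sqrt k}.$$

Suppose that $N(\mu,v^2)$ is within Kolmogorov distance $\delta'$ of $W$. It then gives this interval mass at least $1/(8\sqrt k)$, which forces $v\le7\sigma'\sqrt k\le0.014$. It follows that $W$ gives mass at least $0.99$ to $[\mu-3v,\mu+3v]$, an interval of length less than $1$.

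However, $\mathbb ED^2=1$ and $\mathbb ED^4=3$, so the Paley–Zygmund inequality gives $\Pr[|D|\ge\frac12]\ge\frac3{16}$. By symmetry, each of the events $W\ge\frac12$ and $W\le-\frac12$ has probability at least $\frac3{64}$. An interval of length less than $1$ misses one of these events, so it has mass at most $1-\frac3{64}<0.99$. This is a contradiction. ∎

## 8 Proof of Theorem 3: the moment condition cannot be dropped

Let $S$ satisfy $\Pr[S>x]=1/\ln x$ for $x\ge e$. Use the first $t$ bases of Section 7 as columns $a_1,\dots,a_{tn}$, with independent sources $S_iZ_i$. Add one more source, uniform on $\{-1,1\}$. Its column is $a$ in the matrix $A$ and $a'$ in the matrix $A'$, where $a$ and $a'$ are distinct vectors of another basis. Both source laws are fixed and non-Gaussian, and Fact 11 applies to $A$ and $A'$.

Conditionally on the $S_i$, the first $tn$ sources contribute a centered Gaussian vector with covariance
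$$\Gamma=\sum_iS_i^2a_ia_i^\top .$$
Put $L=e^{\sqrt t}$. The random matrices $\mathbf 1\{S_i>L\}a_ia_i^\top$ are independent and positive semidefinite, have operator norm at most $1$, and have total expectation $\sqrt t\,I$. The matrix Chernoff bound [Tro12, Theorem 1.1] says that their sum has least eigenvalue at least $\sqrt t/2$, except with probability $ne^{-\sqrt t/8}$. In that case $\Gamma\succeq L^2I$ for large $n$.

When $\Gamma\succeq L^2I$, the laws $N(xa,\Gamma)$ and $N(xa',\Gamma)$ are within total variation distance $2/L$ for each $x\in\{-1,1\}$. The two laws of $Y$ are therefore within
$$ne^{-\sqrt t/8}+2e^{-\sqrt t}=\exp(-\Omega(n^{1/8})).$$
Fact 11 completes the proof. ∎
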